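# The Freiheitssatz and algebraically closed skew fields in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Freiheitssatz for one-relator associative algebras over an arbitrary field. We construct noncommutative algebraically closed skew fields in every characteristic, and we prove Makar-Limanov's asymptotic rank conjecture over every field. These statements were known in characteristic zero. The proof has parallels with the stacking and blow-up strategy that Chen and Lodha used to solve the Wiegold problem.

## 1. Introduction

Algebras are associative and unital. For an algebra $R$ over a field $k$, write
$$R\langle s\rangle=R*_k k[s]=\bigoplus_{j\ge0}R^{\otimes(j+1)},$$
where $a_0sa_1\cdots sa_j$ corresponds to $a_0\otimes\dots\otimes a_j$. The component of $f$ of *degree* $j$ in $s$ is denoted $f_j$. We call $f$ *nonconstant* if $f\ne f_0$. A skew field $D$ with centre $Z$ is *algebraically closed* if every nonconstant element of $D*_ZZ[s]$ has a root in $D$.

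### Previous results

The Freiheitssatz for associative algebras, a conjecture usually attributed to Cohn, says that if $f\in k\langle x_1,\dots,x_n\rangle$ involves $x_n$, then $k\langle x_1,\dots,x_{n-1}\rangle$ embeds in $k\langle x_1,\dots,x_n\rangle/(f)$.

Makar-Limanov [ML] proved it in characteristic zero in 1985, by constructing a noncommutative algebraically closed skew field. Kolesnikov [K] simplified that construction. Makar-Limanov and Umirbaev [MU1, MU2] list the case of positive characteristic as open, and note that its Poisson analogue is false. An earlier preprint [X] announced the result over all fields. I know of no accepted proof, and nothing from [X] is used here.

Makar-Limanov also conjectured that every nonconstant noncommutative polynomial has matrix values of arbitrarily small normalized rank; see [BV, V]. Rowen and Vishne [RV] obtained partial results. Yan, Shen and Yang [YSY] recently proved the conjecture in characteristic zero.

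### New results

Call $A$ a *PBW algebra* if it has an exhaustive algebra filtration $A_{\le0}\subseteq A_{\le1}\subseteq\cdots$ whose associated graded algebra is a commutative polynomial ring in at most countably many homogeneous variables. Examples are Weyl algebras and enveloping algebras of Lie algebras of at most countable dimension. The latter include the free algebras $k\langle x_1,\dots,x_n\rangle$.

**Theorem A.** *Let $A$ be a PBW algebra over any field, and let $f\in A\langle s\rangle$ be nonconstant. Then $A\to A\langle s\rangle/(f)$ is injective. In particular, the Freiheitssatz holds over every field.*

**Theorem B.** *Let $A$ be a PBW algebra over any field $k$. There is a noncommutative algebraically closed skew field $D$, with centre $Z\supseteq k$, that contains $A\otimes_kZ$.*

**Theorem C.** *Let $k$ be any field, let $f\in k\langle x_1,\dots,x_n\rangle$ involve $x_n$, and let $0\ne g\in k\langle x_1,\dots,x_{n-1}\rangle$. For every $\sigma>0$ there are $N\ge 1$ and $X\in M_N(k)^n$ with*
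$$\operatorname{rank}f(X)<\sigma N,\qquad \operatorname{rank}g(X)>(1-\sigma)N.$$

The case $g=1$ of Theorem C is the rank conjecture.

### Method

Chen and Lodha [CL] prove a Freiheitssatz for free products of left-orderable groups. They do not try to make the relator act trivially. They only need a *stacking*: an action on the line in which one trajectory of the relator closes up while its prefixes stay apart. Collisions between prefixes are removed one at a time by *blow-ups*, which insert a new action at a finer scale without disturbing what has already been achieved. Proper powers are the only obstruction.

Our proof resembles this strategy, whose terms we borrow, with a valuation in place of the order. A closed trajectory corresponds to a root of the leading form of $f$. Collisions correspond to cancellations in the derivative $\sum(\text{prefix})\,s\,(\text{suffix})$, which make the root multiple. We lower the multiplicity by successive blow-ups, and powers are again the exceptional case. We use a contraction argument where [CL] uses an Euler characteristic count. No theorem of [CL] is needed.

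For example, in characteristic $p$ the equation $s^p=x$ is inseparable. But if $x=\xi^p$ with $\xi$ noncentral, the linear part of $(\xi+s)^p-x$ is
$$\sum_{i=0}^{p-1}\xi^is\,\xi^{p-1-i}=(\operatorname{ad}\xi)^{p-1}s.$$
In the algebra constructed below, this operator is surjective.

The use of differential operators and successive approximation goes back to [ML]. A Newton procedure controlled by multiplicities, followed by compression to matrices, appears in [YSY]. We also use Gerstenhaber's obstruction calculus, overconvergent series in the style of Monsky and Washnitzer, and a version of the Tschirnhaus transformation.

## 2. The algebra $W$

In Sections 2–4, $\kappa$ is an algebraically closed field and $\otimes=\otimes_\kappa$. The letter $q$ denotes a power $p^e$ with $e\ge0$ if $\operatorname{char}\kappa=p>0$, and denotes $1$ in characteristic zero. Gradings of coefficient spaces are called *weights*, to distinguish them from the degree in $s$. All weights are nonnegative integers.

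**Lemma 2.1.** *There is a commutative polynomial ring $S$ over $\kappa$, in countably many homogeneous variables, with commuting $\kappa$-derivations $\partial_1,\partial_2,\dots$ that lower weight by one, such that:*

1. *one of the variables, $y$, has weight zero;*
2. *if $a_1,\dots,a_n\in S$ satisfy $\partial_ia_j=\partial_ja_i$ for all $i,j\le n$, then some $b\in S$ satisfies $\partial_ib=a_i$ for all $i\le n$.*

*Proof.* These properties survive extension of scalars, so we work over the prime field. Start with the polynomial ring in $y$ and zero derivations.

Suppose $a_1,\dots,a_n$ are as in (2) and homogeneous of weight $d$. Adjoin a variable $b_\alpha$ of weight $d+1-|\alpha|$ for each multi-index $\alpha$ supported in $\{n+1,n+2,\dots\}$ with $|\alpha|\le d+1$. Put $b_\alpha=0$ for larger $|\alpha|$, and define
$$\partial_ib_\alpha=\partial^\alpha a_i\quad(i\le n),\qquad \partial_ib_\alpha=b_{\alpha+e_i}\quad(i>n).$$
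The extended derivations commute, as one checks on the $b_\alpha$, and $b_0$ solves the system.

Do this for all of the countably many homogeneous systems, repeat countably many times, and take the union. A general system splits into homogeneous ones. ∎

Let $W$ be the ring of differential operators $S[\xi_1,\xi_2,\dots]$, with
$$[\xi_i,\xi_j]=0,\qquad[\xi_i,a]=\partial_ia\quad(a\in S).$$
As a vector space $W=\kappa[\xi]\otimes S$. We grade this space by giving each $\xi_i$ weight zero. Then $W_{\le d}W_{\le e}\subseteq W_{\le d+e}$, and the associated graded algebra is the commutative polynomial ring
$$P=\kappa[\xi]\otimes S.$$
Thus $W$ is a PBW algebra and a domain. We identify $W$ and $P$ as graded vector spaces. The element $y$ is central in $W$. We write $\partial_i$ also for $\operatorname{ad}\xi_i=1\otimes\partial_i$. Note that $\operatorname{ad}(\xi_i^q)=\partial_i^q$.

**Lemma 2.2.** *Fix $n\ge 1$.*

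**(a)** *If $a_1,\dots,a_n\in W_{\le d}$ satisfy $\partial_i^qa_j=\partial_j^qa_i$, then some $b\in W_{\le d+q}$ satisfies $\partial_i^qb=a_i$ for all $i\le n$.*

**(b)** *For each $\alpha\in\mathbb N^n$ there is $z_\alpha\in S$ of weight $|\alpha|$ such that $\partial^\alpha z_\alpha=1$, and $\partial^\beta z_\alpha=0$ for every other $\beta\in\mathbb N^n$ with $|\beta|\ge|\alpha|$.*

**(c)** *If $\lambda\in\kappa[u_1,\dots,u_n]$ is a nonzero form of degree $r$, then $\lambda(\partial):W\to W$ has a linear right inverse that raises weight by $r$.*

*Proof.* As a graded module over the $\partial_i$, the space $W$ is a direct sum of copies of $S$. So we may work in $S$.

Let $R=\kappa[u_1,\dots,u_n]$ act through the $\partial_i$, and put $\mathfrak m=(u_1,\dots,u_n)$. By the Koszul resolution, Lemma 2.1(2) says that $\operatorname{Ext}^1_R(R/\mathfrak m,S)=0$. By induction on length, $\operatorname{Ext}^1_R(R/I,S)=0$ for every ideal $I$ containing a power of $\mathfrak m$. For such $I$, every homomorphism $I\to S$ therefore extends to $R$.

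For (a), take $I=(u_1^q,\dots,u_n^q)$ and $u_i^q\mapsto a_i$.

For (b), take $I=\mathfrak m^{|\alpha|}$ and the map to $\kappa\subset S$ that extracts the coefficient of $u^\alpha$.

For (c), let $a$ have weight $d$ and take $I=(\lambda)+\mathfrak m^{r+d+1}$. Send $\lambda h$ to $h(\partial)a$ and $\mathfrak m^{r+d+1}$ to zero. This is well defined, because $\lambda h\in\mathfrak m^{r+d+1}$ forces $h\in\mathfrak m^{d+1}$.

In each case the extension sends $1$ to a solution. Discarding superfluous homogeneous components gives the stated weights. ∎

The next lemma embeds any PBW algebra, including $W$ itself, so that all leading coefficients lie in $\kappa[\xi]$. The variable $\pi$ is central.

**Lemma 2.3.** *Let $A$ be a PBW algebra over $\kappa$, with $\operatorname{gr}A=\kappa[x_1,x_2,\dots]$. Define $\iota_q:\operatorname{gr}A\to W$ by $x_i\mapsto\xi_i^q$. There is an algebra homomorphism $\theta_q:A\to W((\pi))$ such that, for $a\in A_{\le d}$ with class $\bar a\in A_{\le d}/A_{\le d-1}$,*
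$$\theta_q(a)=\pi^{-d}\Big(\iota_q(\bar a)+\sum_{m\ge1}\pi^mw_m\Big),\qquad w_m\in W_{\le2qm}.\tag{1}$$

*Proof.* Put $R=\operatorname{gr}A$. Each $W_{\le e}$ is an $R$-bimodule through $\iota_q$. We first show that the map of Hochschild cohomology groups
$$H^2(R,W_{\le e})\to H^2(R,W_{\le e+q})\tag{2}$$
is zero.

Put $D_i=\partial_i^q$. By the Koszul bimodule resolution of a polynomial ring, a class is represented by an alternating family $c_{ij}\in W_{\le e}$ with
$$D_ic_{jl}-D_jc_{il}+D_lc_{ij}=0.$$
We need $b_i\in W_{\le e+q}$ with $D_ib_j-D_jb_i=c_{ij}$. Suppose $b_1,\dots,b_{n-1}$ have been found. For $i<n$ put $a_i=c_{in}+D_nb_i\in W_{\le e}$. Then
$$D_ja_i-D_ia_j=D_jc_{in}-D_ic_{jn}-D_nc_{ij}=0.$$
Lemma 2.2(a) supplies $b_n$ with $D_ib_n=a_i$. Hence (2) is zero.

The Rees algebra $\bigoplus_d\pi^dA_{\le d}$ is free over $\kappa[\pi]$ and reduces to $R$ modulo $\pi$. Identify it with $R[\pi]$, with product
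$$a*b=ab+\sum_{m\ge1}\pi^mB_m(a,b).$$
We construct a $\kappa[\pi]$-linear multiplicative map $\sum_m\pi^mh_m$ from it to $W[[\pi]]$, with $h_0=\iota_q$ and $h_m(R)\subseteq W_{\le(2m-1)q}$ for $m\ge1$. Multiplicativity at order $m$ reads
$$h_0(a)h_m(b)-h_m(ab)+h_m(a)h_0(b)=\sum_{0\le i<m}h_i\big(B_{m-i}(a,b)\big)-\sum_{0<i<m}h_i(a)h_{m-i}(b).$$
If the equations of lower order hold, associativity shows that the right side is a Hochschild $2$-cocycle. Its values lie in $W_{\le(2m-2)q}$. The vanishing of (2) gives the required $h_m$.

The image of $1$ is an idempotent with constant term $1$, so it equals $1$. Inverting $\pi$ gives $\theta_q$. ∎

Fix an enumeration $x_1,x_2,\dots$ of all the variables of $P$. A **blow-up** is one of the following homomorphisms $W\to W((\pi))$:

- the inclusion;
- the map $\theta_q$ of Lemma 2.3, for $A=W$;
- for a sequence $c=(c_i)$ in $\kappa$, the map $\zeta_c$ given by $\xi_i\mapsto c_i+\pi\xi_i$ and $a\mapsto\pi^{-d}a$ for $a\in S$ of weight $d$.

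The map $\zeta_c$ respects the relations of $W$ because $\partial_i$ lowers weight by one. Each blow-up extends to a homomorphism $W\langle s\rangle\to W\langle s\rangle((\pi))$ fixing $s$.

## 3. Valuations and refinement

Let $K$ be the completion of an algebraic closure of $\kappa((\varepsilon))$. It is algebraically closed, with valuation $v$, value group $\mathbb Q$ and residue field $\kappa$. Fix compatible powers $\varepsilon^\gamma$ for $\gamma\in\mathbb Q$, with $v(\varepsilon^\gamma)=\gamma$.

Let $V$ be a graded $\kappa$-space with a homogeneous basis $(e)$. For rational $\eta\ge0$, let $V_\eta$ be the completion of $V\otimes K$ with respect to
$$v_\eta\Big(\sum c_ee\Big)=\min_e\big(v(c_e)-\eta\operatorname{wt}e\big).$$
Then $V_\eta\subseteq V_{\eta'}$ for $\eta'\le\eta$. A multilinear map that raises total weight by at most $r$ extends to these completions, and lowers $v_\eta$ by at most $r\eta$.

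For $a=\sum c_ee\ne0$, define
$$\operatorname{lc}_\eta(a)=\sum\overline{\varepsilon^{-v(c_e)}c_e}\;e\in V,$$
where the sum is over the finitely many $e$ attaining the minimum, and the bar denotes the residue. We abbreviate $v_0$ and $\operatorname{lc}_0$ to $v$ and $\operatorname{lc}$.

**Lemma 3.1.** *Let $0\ne a\in V_{\eta_0}$ with $\eta_0>0$. Then $v_\eta(a)\to v(a)$ as $\eta\to0$. For small $\eta>0$, $\operatorname{lc}_\eta(a)$ is the component of highest weight of $\operatorname{lc}(a)$.*

*Proof.* The first claim follows from
$$v(a)\ge v_\eta(a)\ge(1-\eta/\eta_0)\,v(a)+(\eta/\eta_0)\,v_{\eta_0}(a).$$
For the second, apply the first to $a-\varepsilon^{v(a)}\operatorname{lc}(a)$, whose valuation exceeds $v(a)$. ∎

Each $W_\eta$ is a complete $K$-algebra. It is a domain, because $W$ is a domain and so $v$ is multiplicative. For $\eta>0$ we consider polynomials in
$$\mathcal P_\eta=\bigoplus_{j\ge0}\big(W^{\otimes(j+1)}\big)_\eta.$$
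They have finite degree in $s$ and can be evaluated at any element of $W_\eta$. Their leading coefficients $\operatorname{lc}(f)$ lie in $W\langle s\rangle$.

For a blow-up $\theta$ and rational $\delta>0$, let $\theta^\delta$ be obtained by setting $\pi=\varepsilon^\delta$. Put $\eta'=\delta/(4q)$, where we take $q=1$ unless $\theta=\theta_q$. By (1) and the definition of $\zeta_c$, the resulting series converge for $v_{\eta'}$, and
$$v(\theta^\delta a)\ge v_{\eta'}(\theta^\delta a)\ge v_{2\delta}(a).\tag{3}$$
So whenever $2\delta\le\eta$, we obtain continuous homomorphisms $W_\eta\to W_{\eta'}$ and $\mathcal P_\eta\to\mathcal P_{\eta'}$. They are compatible with substitution.

Since $\iota_q$ is injective, (1) also gives
$$v(\theta_q^\delta a)=v_\delta(a),\qquad\operatorname{lc}(\theta_q^\delta a)=\iota_q(\operatorname{lc}_\delta a)\qquad(0\ne a\in\mathcal P_\eta).\tag{4}$$
Here $\operatorname{lc}_\delta a$ is read in $P\langle s\rangle$. In particular, $\theta_q^\delta$ is injective. So is $\zeta_c^\delta$: it is the isometry $\xi\mapsto\xi+c$ followed by a rescaling of the monomial basis.

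An **enlargement** is a finite composite of such maps $\theta^\delta$ and of inclusions $W_\eta\subseteq W_{\eta'}$ with $0<\eta'\le\eta$. It is an injective homomorphism of $K$-algebras.

Call $f\in\mathcal P_\eta$ **solvable** if there are an enlargement $\Theta:W_\eta\to W_{\eta'}$ and $t\in W_{\eta'}$ with $(\Theta f)(t)=0$. Call $F\in W\langle s\rangle$ **good** if, for every $\eta>0$, every $f\in\mathcal P_\eta$ with $\operatorname{lc}f=F$ is solvable.

The next lemma plays the role of the blow-up lemma in [CL, Section 5].

**Lemma 3.2 (refinement).** *Let $F\in W\langle s\rangle$, let $\theta$ be a blow-up, let $\tau\in W_{\le d}((\pi))$ for some $d$, and let $m\in\mathbb Z$. Suppose that*
$$(\theta F)(\tau+\pi^ms)=\pi^hG+(\text{higher powers of }\pi)$$
*with $G\ne0$ good. Then $F$ is good.*

*Proof.* Let $\operatorname{lc}f=F$. After scaling, $f=F+f'$ with $v(f')>0$. For small $\delta>0$ put
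$$g(s)=(\theta^\delta f)\big(\tau(\varepsilon^\delta)+\varepsilon^{m\delta}s\big).$$
The contribution of $F$ to $g$ has valuation $h\delta$ and leading coefficient $G$. By (3), the contribution of $f'$ has valuation at least $v_{2\delta}(f')-C\delta$, with $C$ independent of $\delta$. By Lemma 3.1, this exceeds $h\delta$ for small $\delta$.

Hence $\operatorname{lc}g=G$, so $g$ is solvable. A root of $g$ after an enlargement gives a root of $f$ after the composite enlargement. ∎

## 4. Every equation has a root

**Theorem 4.1.** *Every nonconstant $F\in W\langle s\rangle$ is good.*

We first fix notation. For a polynomial ring $R=\kappa[x_1,\dots,x_n]$ and $\alpha\in\mathbb N^n$, put
$$s_\alpha=(\operatorname{ad}x)^\alpha s\in R\langle s\rangle.$$
We call $s_\alpha$ a letter of *order* $|\alpha|$. Identify $R^{\otimes(j+1)}$ with $\kappa[x^{(0)},\dots,x^{(j)}]$. Then, for $b\in R$,
$$b\,s_{\alpha_1}\cdots s_{\alpha_j}=b(x^{(0)})\prod_{i=1}^j\big(x^{(i-1)}-x^{(i)}\big)^{\alpha_i}.\tag{5}$$
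So the words in the $s_\alpha$ form a basis of $R\langle s\rangle$ as a left $R$-module. The same computation shows that the words in $y$ and the $s_\alpha$ are left linearly independent over $R$ in $R[y]\langle s\rangle$.

For nonconstant $F\in R\langle s\rangle$, let $r(F)$ be the least order of a letter occurring in $F$. Define a commutative polynomial $F^\flat(a)$ over $R$ by substituting a commuting variable $a_\alpha$ for each letter of order $r(F)$, and zero for each letter of larger order.

When $R=\kappa[\xi_1,\dots,\xi_n]\subset W$, the substitution $s\mapsto\tau+s$ sends $s_\alpha$ to $\partial^\alpha\tau+s_\alpha$.

*Proof of Theorem 4.1.* We use induction on $\mu=\deg F\ge1$. Assume that all nonconstant polynomials of degree less than $\mu$ are good.

A **stacking** of a polynomial $F$ of degree $\mu$ is a pair $(\theta,\tau)$ as in Lemma 3.2 such that $(\theta F)(\tau)=0$ and $(\theta F)(\tau+s)$ has a nonzero component of degree less than $\mu$.

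A polynomial with a stacking is good. Indeed, let $j$ be the least degree occurring in $(\theta F)(\tau+s)$, so that $0<j<\mu$. For large $m$, the lowest $\pi$-coefficient of $(\theta F)(\tau+\pi^ms)$ is homogeneous of degree $j$, and Lemma 3.2 applies.

### Step 1. Reduction to constant coefficients

We apply Lemma 3.2 three times, always with $\tau=0$.

The inclusion, with $m=-1$, replaces $F$ by $F_\mu$. Next, $\theta_1$ with $m=0$ replaces this by a nonzero homogeneous element of degree $\mu$ in $\kappa[\xi_1,\dots,\xi_n]\langle s\rangle$, for some $n\ge1$. Finally,
$$\zeta_c\big(b(\xi)s_{\alpha_1}\cdots s_{\alpha_\mu}\big)=\pi^{\sum|\alpha_i|}\,b(c+\pi\xi)\,s_{\alpha_1}\cdots s_{\alpha_\mu}.$$
Choose $c$ so that the coefficient of some word of least total order does not vanish at $c$, and use $\zeta_c$ with $m=0$.

It therefore suffices to treat a nonzero $\kappa$-linear combination $H$ of words of length $\mu$ in the $s_\alpha$, all of the same total order.

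### Step 2. Either $H$ has a stacking or it is a power

We show that if $H$ has no stacking, then
$$H=\ell^\mu,\qquad\ell=\sum_{|\alpha|=r}\lambda_\alpha s_\alpha\ne0,\qquad\lambda_\alpha\in\kappa,\tag{6}$$
where $r=r(H)$. This is clear for $\mu=1$, so let $\mu\ge2$.

Let $U$ be the space of tuples $a=(a_\alpha)_{|\alpha|=r}$ with entries in $\kappa$. For $a\in U$ put $\tau_a=y\sum a_\alpha z_\alpha$. Then $H(\tau_a+s)$ is obtained from $H$ by replacing $s_\alpha$ with $s_\alpha+a_\alpha y$ whenever $|\alpha|=r$. In particular,
$$H(\tau_a)=y^\mu H^\flat(a).$$

Regard $a$ as a functional on the span of the letters, vanishing on letters of order greater than $r$. In the component of degree $\mu-1$ of $H(\tau_a+s)$, the position of $y$ records which letter was replaced. Different positions cannot cancel. So this component vanishes exactly when the contraction of $H$ with $a$ vanishes in each of the $\mu$ positions. Such $a$ form a linear subspace $U_0$. It is proper, since a letter of order $r$ occurs in $H$.

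If $H^\flat$ has a zero $a\notin U_0$, then the inclusion and $\tau_a$ form a stacking.

Otherwise the zero set of $H^\flat$ lies in $U_0$. Then $H^\flat\ne0$, and $U_0$ is a hyperplane because it contains a hypersurface. Since $H^\flat\neq0$, the common total order of the words of $H$ is $\mu r$. So all their letters have order exactly $r$, and $H\in(U^*)^{\otimes\mu}$. The vanishing of the contractions now gives $H\in(U_0^\perp)^{\otimes\mu}$. As $U_0^\perp$ is a line and $\kappa$ is algebraically closed, (6) follows.

It remains to prove that $\ell^\mu$ is good. Let
$$f=\ell^\mu+f',\qquad v(f')>0.$$
By Lemma 2.2(c), there is a linear map $\rho:W\to W$, raising weight by $r$, with $\ell(\rho b)=b$. By Lemma 3.1, we may decrease $\eta>0$ so that
$$v_\eta(f')-r\eta\deg f>0.\tag{7}$$

If $\mu=1$, then (7) makes $b\mapsto-f'(\rho b)$ a strict contraction of the ball $\{v_\eta\ge0\}$ in $W_\eta$. Its fixed point satisfies $f(\rho b)=0$. This settles $\mu=1$. From now on, $\mu\ge2$.

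### Step 3. A Tschirnhaus transformation

We translate $s$ so that either $f$ acquires a root, or a leading form at a finer scale is no longer a power.

Let $\varphi:P\to\kappa$ take the constant term, and put $P_+=\ker\varphi$. Write $W_+$ for the same subspace of $W$. The component of degree $\mu-1$ of $(\ell+b)^\mu$ is
$$J(b)=\sum_{i=0}^{\mu-1}\ell^i\,b\,\ell^{\mu-1-i}.$$
Write $J_W$ or $J_P$ according as this is computed in $W\langle s\rangle$ or $P\langle s\rangle$. The map $J_W$ does not raise weight, and its associated graded map is $J_P$.

In the commutative domain $P^{\otimes\mu}$ we have
$$J_P(b)=\Lambda\cdot\big(b^{(0)}+\dots+b^{(\mu-1)}\big).\tag{8}$$
Here $\Lambda\ne0$ is the tensor $\ell^{\mu-1}$, which has weight zero, and $b^{(i)}$ is $b$ placed in factor $i$. Thus $J_P(b)\in\kappa\Lambda$ only if $b\in\kappa$. So $J_P$ is injective on $P_+$, and we can choose a graded complement
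$$P^{\otimes\mu}=J_P(P_+)\oplus C\qquad\text{with }\Lambda\in C.$$

The map $W_+\oplus C\to W^{\otimes\mu}$ given by $(b,c)\mapsto J_W(b)+c$ has bijective associated graded map. It is therefore bijective, and its inverse does not raise weight. Let $\Phi:W^{\otimes\mu}\to W_+$ be the first component of the inverse. Since $J_W(1)=\mu\Lambda\in C$, we have
$$\ker\Phi=C,\qquad\Phi J_W(\beta+b)=b\quad(\beta\in\kappa,\ b\in W_+).$$

Now let $\beta$ be a central variable of weight zero, and extend all maps linearly over $\kappa[\beta]$. We have
$$f\big(\rho(\beta+b)+s\big)=(\beta+b+\ell)^\mu+f'\big(\rho(\beta+b)+s\big).$$
The component of degree $\mu-1$ is killed by $\Phi$ exactly when
$$b=-\Phi\Big(f'\big(\rho(\beta+b)+s\big)_{\mu-1}\Big).$$
By (7), the right side is a strict contraction of the ball $\{v_\eta\ge0\}$ in $(W_+[\beta])_\eta$. Its fixed point $b(\beta)$ has positive valuation.

Consider the scalar power series
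$$Q(\beta)=\varphi\Big(f\big(\rho(\beta+b(\beta))\big)\Big).$$
Its coefficients lie in the valuation ring of $K$ and tend to zero, and its reduction is $\beta^\mu$. By Weierstrass preparation [BGR, §5.2.2], it is a unit times a monic polynomial with reduction $\beta^\mu$. So it has a root $\beta_0\in K$ with $v(\beta_0)>0$.

Put $t=\rho(\beta_0+b(\beta_0))$ and $g(s)=f(t+s)$. Since $v(t)>0$, we obtain
$$v(g-\ell^\mu)>0,\qquad\varphi(g_0)=0,\qquad\Phi(g_{\mu-1})=0.\tag{9}$$
If $g_0=0$, then $t$ is a root of $f$. So assume $g_0\ne0$.

By Lemma 3.1, choose a rational $\delta$ with $0<2\delta\le\eta$ such that $v_\delta(g-\ell^\mu)>0$ and, for each nonzero $g_j$, $\operatorname{lc}_\delta(g_j)$ is the component of highest weight of $\operatorname{lc}(g_j)$. Put
$$\gamma=\min_{j<\mu}\frac{v_\delta(g_j)}{\mu-j}>0,\qquad G=\operatorname{lc}_\delta\big(g(\varepsilon^\gamma s)\big)\in P\langle s\rangle.$$
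Then $G=\ell^\mu+\sum_{j<\mu}G_j$. Each $G_j$ is zero or $\operatorname{lc}_\delta(g_j)$, and at least one $G_j$ with $j<\mu$ is nonzero. Since $P_+$ and $C$ are graded, (9) gives
$$G_0\in P_+,\qquad G_{\mu-1}\in C.\tag{10}$$

Let $E$ be an algebraic closure of the fraction field $E_0$ of $P$.

**Claim.** *There is no $b\in E$ with $G=(\ell+b)^\mu$ in $E\langle s\rangle=E*_\kappa\kappa[s]$.*

Suppose there is. Formula (8) holds in $E^{\otimes\mu}$, so
$$\Lambda\cdot\sum_i b^{(i)}=G_{\mu-1}\in E_0^{\otimes\mu}.$$
If $b\notin E_0$, choose $E_0$-linear maps $\psi,\psi':E\to E_0$ with $\psi(1)=0$, $\psi(b)=1$ and $\psi'(1)=1$. Applying $\psi\otimes\psi'\otimes\dots\otimes\psi'$ gives $\Lambda=0$, which is false.

So $b\in E_0$. Since $b^\mu=G_0\in P$ and $P$ is integrally closed, $b\in P$. Now $J_P(b)\in C$ by (10), which forces $b\in\kappa$. Then $b^\mu\in P_+$ forces $b=0$. This contradicts $G\ne\ell^\mu$ and proves the claim.

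By (4), for **every** $q$ the polynomial $(\theta_q^\delta g)(\varepsilon^\gamma s)$ has leading coefficient $\iota_q(G)$. To show that $f$ is solvable, it suffices to find one $q$ for which $\iota_q(G)$ is good.

### Step 4. Lowering the degree

Choose $n$ so that $G$ and $\ell$ have coefficients in $\kappa[x_1,\dots,x_n]\subset P$. Expand them in the letters $(\operatorname{ad}x)^\alpha s$, and now put $r=r(G)$. We use the elements $z_\alpha$ of Lemma 2.2(b) for this $n$. The map $\iota_q$ sends $(\operatorname{ad}x)^\alpha s$ to $s_{q\alpha}=(\operatorname{ad}\xi)^{q\alpha}s$.

Every letter of $\ell$ has order at least $r$. Indeed, by (5), the part of least total order of $G_\mu=\ell^\mu$ involves the letters of least order of $\ell$.

*Case 1: $G^\flat$ does not depend on the variables $a_\alpha$.*

Take $q=1$. Choose a letter of order $r$ occurring in $G$, with index $\alpha$, and put $\tau=\pi^{-1}yz_\alpha$. Then $(\iota_1G)(\tau+s)$ is obtained from $\iota_1G$ by replacing $s_\alpha$ with $s_\alpha+\pi^{-1}y$.

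This does not change the component of degree $\mu$. By the assumption on $G^\flat$, it does not change the component of degree zero either. The coefficient of $\pi^{-1}$ is nonzero, by the independence of words in $y$ and the letters. So the lowest $\pi$-coefficient is nonconstant of degree less than $\mu$. By induction and Lemma 3.2, $\iota_1G$ is good.

*Case 2: $G^\flat$ depends on the variables $a_\alpha$.*

Then $G^\flat$ has a zero $(a_\alpha)$ in $E$ whose entries are algebraic over $\kappa(x_1,\dots,x_n)$. Choose $q$ so that they are separable over $\kappa(x_1^{1/q},\dots,x_n^{1/q})$. Write $u_i=x_i^{1/q}$ and
$$B=\kappa[u_1,\dots,u_n][(a_\alpha)]\subset E.$$

By separability, $B$ is finite étale over a nonempty open subset of $\operatorname{Spec}\kappa[u]$. At a point $c\in\kappa^n$ of this subset, Hensel's lemma gives a $\kappa[u]$-algebra homomorphism $B\to\kappa[[u-c]]$. It is injective, because $B$ is a domain algebraic over $\kappa[u]$.

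For $b\in B$ write $\hat b=b(c+\pi\xi)\in\kappa[\xi][[\pi]]$. The induced maps
$$B^{\otimes j}\to\kappa[\xi]^{\otimes j}[[\pi]]\tag{11}$$
are injective. This holds because $\kappa[[u-c]]^{\otimes j}$ embeds in the power series ring in $jn$ variables, and $\pi$ only records total degree.

Extend $c$ by zeros. On $\kappa[x_1,\dots,x_n]$, the map $b\mapsto\hat b$ equals $\zeta_c\iota_q$. Put
$$\tau=\pi^{-qr}\sum_{|\alpha|=r}\hat a_\alpha\,z_{q\alpha}\in W_{\le qr}((\pi)).$$
The map $\zeta_c\iota_q$ sends $(\operatorname{ad}x)^\alpha s$ to $\pi^{q|\alpha|}s_{q\alpha}$. At $s=\tau$, this takes the value $\hat a_\alpha$ if $|\alpha|=r$, and zero if $|\alpha|>r$. Therefore
$$(\zeta_c\iota_qG)(\tau)=\widehat{G^\flat(a)}=0,\qquad(\zeta_c\iota_q\ell)(\tau)=-\hat b\quad\text{for some }b\in B.$$

Suppose $(\zeta_c\iota_qG)(\tau+s)$ has no nonzero component of degree less than $\mu$. Then it equals $(\zeta_c\iota_q\ell)^\mu$. Substituting $s-\tau$ for $s$ gives
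$$\zeta_c\iota_qG=(\zeta_c\iota_q\ell+\hat b)^\mu.$$
By the injectivity of (11), $G=(\ell+b)^\mu$, contrary to the Claim.

So $(\zeta_c,\tau)$ is a stacking of $\iota_qG$, and $\iota_qG$ is good. This completes the induction. ∎

**Corollary 4.2.** *For $\eta>0$, every nonconstant $f\in W_\eta*_KK[s]$ has a root after an enlargement.*

*Proof.* The algebraic tensor powers of $W_\eta$ over $K$ embed in the spaces $(W^{\otimes j})_\eta$. Indeed, the coordinate functionals span the dual of each finite-dimensional subspace of $W_\eta$. So the image of $f$ in $\mathcal P_\eta$ is nonconstant. For large $m$, the polynomial $f(\varepsilon^{-m}s)$ has a nonconstant leading coefficient. Apply Theorem 4.1. ∎

## 5. Proofs of Theorems A and B

Let $A$ be a PBW algebra over $k$, and take $\kappa=\bar k$. Apply Lemma 2.3 to $A\otimes_k\kappa$ with $q=1$, and set $\pi=\varepsilon$. This gives a homomorphism
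$$A\otimes_kK\to W_{1/4}.\tag{12}$$
It is injective, by the computation that gave (4).

**Proof of Theorem A.** Since (12) is injective, $f$ remains nonconstant in $W_{1/4}*_KK[s]$. By Corollary 4.2, it has a root after an enlargement. Evaluation at this root is a homomorphism on $A\langle s\rangle/(f)$ whose restriction to $A$ is injective. ∎

**Proof of Theorem B.** Replacing $A$ by $A[x]$ if necessary, assume $A\neq k$. First suppose that $k$ is countable.

We construct a chain of enlargements $W_{\eta_0}\to W_{\eta_1}\to\cdots$, which we treat as inclusions, and an increasing chain of countable $k$-subalgebras $D_i\subset W_{\eta_i}$. We start with $\eta_0=1/4$ and $D_0=A$, and require:

1. each finite subset of $D_i$ that is linearly dependent over $K$ satisfies a nontrivial linear relation with coefficients in $K\cap D_{i+1}$;
2. each polynomial with coefficients in some $D_i$ that is nonconstant over $K$ has a root in some $D_j$.

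Each stage creates only countably many polynomials, and enlargements preserve nonconstancy. We can therefore schedule them so that one is treated at each stage, by Corollary 4.2, and each is eventually treated. At each stage we also adjoin the countably many scalars required by (1).

Put $D=\bigcup D_i$ and $Z=D\cap K$. For $0\ne a\in D$, the polynomial $as-1$ has a root in $D$. So $D$ is a skew field, and $Z$ is a central subfield.

By (1), $D$ and $K$ are linearly disjoint over $Z$. Hence a nonconstant element of $D*_ZZ[s]$ remains nonconstant over $K$, and has a root in $D$ by (2).

If $a\in D\setminus Z$, then $as-sa-1$ is nonconstant. It has a root, so $a$ is not central. Thus the centre of $D$ is exactly $Z$, and $D$ is algebraically closed. By (12), $D$ contains $A\otimes_kZ$. In particular $D\ne Z$.

The field $Z$ is algebraically closed. Indeed, a nonconstant polynomial over $Z$ has a root in $D$ and splits over $K$. Since $\bigcup W_{\eta_i}$ is a domain, that root lies in $K\cap D=Z$.

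Now let $k$ be arbitrary. The structure constants of $A$ in a basis of ordered monomials lie in a countable subfield $k_0$. So $A=A'\otimes_{k_0}k$ for a PBW algebra $A'$ over $k_0$. Construct $D$ for $A'$.

Being an algebraically closed skew field is expressed by first-order sentences. For each $m$ and $d$, one says that if $e_1,\dots,e_m$ are independent over the centre, then
$$\sum_{j\le d}\ \sum_{i_0,\dots,i_j}c_{i_0\dots i_j}\,e_{i_0}s\cdots se_{i_j}$$
has a root whenever the coefficients are central and one with $j>0$ is nonzero.

Take an elementary extension $D^*$ of $D$ whose centre $Z^*$ is uncountable and has cardinality greater than $|k|$. Then $Z^*$ is algebraically closed, so $k$ embeds in $Z^*$ over $k_0$. A basis of $A'$ remains independent over $Z^*$. Hence $D^*$ contains $A'\otimes_{k_0}Z^*=A\otimes_kZ^*$. ∎

## 6. Proof of Theorem C

It suffices to find matrices over $\kappa=\bar k$. Their entries lie in a finite extension of $k$, and restriction of scalars preserves normalized ranks.

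Apply (12) to $k\langle x_1,\dots,x_{n-1}\rangle$, and then apply Corollary 4.2 twice. This gives a common zero $a=(a_1,\dots,a_{n+1})$, in some $W_\eta$, of
$$h_1=f,\qquad h_2=g\,x_{n+1}-1.$$
It is enough to find matrices on which both $h_1$ and $h_2$ have normalized rank less than $\sigma$.

Let $d\ge1$ bound the total degrees of $h_1$ and $h_2$. Choose an integer $c\ge1$ with $v(a_i)\ge-c$ for all $i$, and an integer $M>dc$.

**Truncation.** Every finite extension of $\kappa((\varepsilon))$ has the form $\kappa((\pi))$ for a uniformizer $\pi$. By density and continuity, there is such an extension, with $v(\pi)=1/e$, and there are $a_i'\in W[\pi,\pi^{-1}]$ with $v(a_i')\ge-c$ and $v(h_j(a'))\ge M$. Put $L=Me$ and $b=dce$. Then
$$a_i'\in\pi^{-ce}U[\pi],\qquad h_j(a')\in\pi^LW[\pi],$$
for some finite-dimensional subspace $U\subset W$ containing $1$.

**An almost invariant subspace.** The elements of $U$ involve finitely many $\xi_i$ and finitely many variables of $S$. These elements, together with the iterated derivatives of those variables by the corresponding $\partial_i$, span a Lie algebra. It is finite-dimensional because the $\partial_i$ lower weight. By the Poincaré–Birkhoff–Witt theorem, $\dim U^m$ grows at most polynomially in $m$.

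We can therefore choose $m$ so that $V'=U^m$ and $V=U^{m+d}$ satisfy
$$\dim(V/V')\le\frac1M\dim V.$$

**Compression.** Put $T=\bigoplus_{0\le l<L}V\pi^l$. Define a projection $\Pi:W[\pi,\pi^{-1}]\to T$ by applying a fixed linear projection $W\to V$ to each coefficient and discarding the other powers of $\pi$. Define $X_i\in\operatorname{End}_\kappa(T)$ by $X_iw=\Pi(a_i'w)$.

Let $w\in T'=\bigoplus_{b\le l<L}V'\pi^l$. For every word $\omega$ of length at most $d$, we have $\omega(a')w\in V[\pi]$. Induction on the length $|\omega|$ then gives
$$\omega(X)w\equiv\omega(a')w\pmod{\pi^{L-|\omega|ce}\,W[\pi]}.$$
Hence $h_j(X)$ maps $T'$ into $\bigoplus_{L-b\le l<L}V\pi^l$, which has dimension $b\dim V$.

The codimension of $T'$ in $T$ is at most $b\dim V+L\dim(V/V')$. Since $\dim T=L\dim V$, we obtain
$$\frac{\operatorname{rank}h_j(X)}{\dim T}\le\frac{2b}{L}+\frac1M=\frac{2dc+1}{M}.$$
The numbers $d$ and $c$ do not depend on $M$. Taking $M$ large proves the theorem. ∎
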